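\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\detp}{{\det}_+}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Minimal surfaces in Cartan--Hadamard manifolds]
{The sharp isoperimetric inequality for minimal surfaces in
Cartan--Hadamard three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact minimal surface in a three-dimensional
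Cartan--Hadamard manifold satisfies $L^2\ge4\pi A$, with equality only for flat
round discs. Nothing is assumed about its topology, boundary or stability. This
follows from a sharp $L^1$ Michael--Simon inequality in codimension at most two,
which we prove in Cartan--Hadamard manifolds of any dimension whose curvature
two-forms have vanishing wedge products. When the three-manifold has curvature
at most $\kappa<0$, we also obtain the sharp bound $L^2\ge4\pi A-\kappa A^2$ for
$|\kappa|A\le3\pi/4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The generalized Cartan--Hadamard conjecture has recently been proved by OpenAI
\cite{OAI1}, and with its full rigidity statement by Agnoletto, Da Silva,
Nardulli and Resende \cite{ADNR}. The sharp Euclidean filling inequality is now
known in all $\mathrm{CAT}(0)$ spaces as well \cite{OAI2,Lytchak}. These theorems
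bound the \emph{least} volume spanned by a given boundary. The classical
isoperimetric problem for minimal surfaces asks for the same bound on every
\emph{critical point} of the area. It is not a consequence of the filling
inequality, because a minimal surface, such as an unstable catenoid, can have
more area than the least filling of its boundary. Here we solve this problem, for
the Euclidean comparison, in all Cartan--Hadamard three-manifolds.

By a Cartan--Hadamard manifold we mean a smooth, complete and simply connected
Riemannian manifold with $\Sec\le0$. Submanifolds are smooth, compact and
immersed. They may have boundary and need not be orientable. We write $\II$ for
the second fundamental form and $H=\tr\II$ for the mean curvature vector. A
submanifold is a \emph{flat round ball} if it is a distance-preserving embedding
of a closed Euclidean ball.

\begin{theorem}\label{thm:surfaces}
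Let $M^3$ be a Cartan--Hadamard manifold with $\Sec\le\kappa\le0$, and let
$\Sigma$ be a surface in $M$. Put $A:=|\Sigma|$ and
$L:=|\partial\Sigma|+\int_\Sigma|H|$.
\begin{enumerate}
\item[(i)] We have $L^2\ge4\pi A$. Equality holds if and only if $\Sigma$ is a
flat round disc.
\item[(ii)] If $|\kappa|A\le3\pi/4$, then $L^2\ge4\pi A-\kappa A^2$.
\end{enumerate}
In particular, $|\partial\Sigma|^2\ge4\pi|\Sigma|$ for every minimal surface
$\Sigma$ in $M$.
\end{theorem}

\begin{remark}
Round totally geodesic discs in the space form of curvature $\kappa$ give
equality in (ii). We do not expect the restriction on $A$ to be necessary.
\end{remark}

In Euclidean space, the inequality for minimal discs is due to Carleman
\cite{Carleman}. Li, Schoen and Yau \cite{LSY} allowed two boundary components,
and Brendle \cite{Brendle} removed all topological assumptions in codimension at
most two. In a curved ambient space, minimal discs are covered by the Gauss
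equation and the intrinsic inequalities of Weil and Bol \cite{Weil,Bol}. Choe and
Gulliver \cite{CG} treated minimal surfaces in hyperbolic space with radially
connected boundary. Choe \cite{Choe} treated those with at most two boundary
components in Cartan--Hadamard manifolds, and Schulze \cite{Schulze} treated
area minimizers. For arbitrary minimal surfaces in variable nonpositive
curvature, the earlier results known to us have non-sharp constants
\cite{HS,Castillon}.

\subsection{The sharp Sobolev inequality}

The Sobolev inequality of Allard and of Michael and Simon \cite{Allard,MS} was
extended to Cartan--Hadamard manifolds by Hoffman and Spruck \cite{HS}. Its $L^2$
version is now known with the sharp constant \cite{OAI1,ADNR,CM}; see also
\cite{ChenMa}. The $L^1$ version is the one that contains the isoperimetric
inequality, and it does not follow from the $L^2$ version. Brendle found its
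sharp form in codimension at most two, in Euclidean space \cite{Brendle} and then
under nonnegative sectional curvature \cite{Brendle2}. In Euclidean space, Han
and Xu reached codimension four, as reported in \cite{CM}.

We prove the sharp $L^1$ inequality in nonpositive curvature, assuming that the
curvature tensor $R$ satisfies, at every point,
\begin{equation}\label{eq:wedge}
\langle R(\cdot,\cdot)v_1,v_2\rangle\wedge\langle R(\cdot,\cdot)v_3,v_4\rangle=0
\qquad\text{for all tangent vectors }v_1,\dots,v_4 .
\end{equation}
Let $|B^n|$ be the volume of the Euclidean unit ball.

\begin{theorem}[Michael--Simon inequality]\label{thm:MS}
Let $Z^N$ be a Cartan--Hadamard manifold satisfying \eqref{eq:wedge}, and let
$\Sigma^n$ be a submanifold of $Z$ with $n\ge2$ and $N\le n+2$. For every smooth
positive function $f$ on $\Sigma$,
\begin{equation}\label{eq:MS}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma}f
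\ \ge\ n|B^n|^{1/n}\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}.
\end{equation}
Equality holds if and only if $f$ is constant and $\Sigma$ is a flat round ball.
\end{theorem}

\begin{remark}
Condition \eqref{eq:wedge} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $N\le3$. There are no nonzero four-forms.
\item[(b)] The nullity space of $R$ has codimension at most three at every point,
as in $M^3\times\R^k$. The curvature forms then descend to a space of dimension
at most three.
\item[(c)] $Z=(\R^{N-1}\times\R,\ dx^2+h(x)^2dt^2)$, with $h$ smooth, positive
and convex. Every curvature form is divisible by $dt$. These manifolds have no
nullity if $\Hess h>0$.
\end{enumerate}
\end{remark}

\begin{remark}
By Schwarz symmetrization, the minimal submanifolds covered by
Theorem~\ref{thm:MS} also satisfy the Euclidean P\'olya--Szeg\H o, Faber--Krahn
and $L^p$-Sobolev inequalities with their sharp constants.
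\end{remark}

\subsection{Contribution and relation to earlier work}

Brendle's proof, which develops Cabr\'e's use of the
Alexandrov--Bakelman--Pucci method \cite{Cabre}, has a local part and a global
part. The local part bounds a determinant by the solution of a Neumann problem,
and we use it unchanged in Section~\ref{sec:MS}. The global part bounds the
integral of this determinant from below. In \cite{Brendle2} that is done with an
upper bound for the Jacobian of the exponential map, and this bound fails in
negative curvature.

Our contribution is a replacement for the global part,
Proposition~\ref{prop:mass}. We extend the solution from $\Sigma$ to its convex
envelope in $Z$, and integrate a closed form over the graph of the
subdifferential. The integral is a topological constant. Convexity gives the
curvature term of the form a favorable sign, and the remaining term is carried by
$\Sigma$. The topology of $\Sigma$ never enters. For
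Theorem~\ref{thm:surfaces}(ii) we keep the curvature term and use a nonlinear
Neumann problem.

Several ingredients are borrowed. Combining convex hulls with the Gauss--Bonnet
theorem is Kleiner's idea \cite{Kleiner}, and Lemma~\ref{lem:envelope}(iii) is an
analogue for functions of the convex hull lemmas in \cite{Kleiner,GS}. Ghomi
\cite{Ghomi} used the Chern--Gauss--Bonnet theorem to prove the total curvature
and isoperimetric inequalities for \emph{domains} under hypothesis (b); this is
the closest earlier work in nonpositive curvature. Our closed form is the Thom
form of Chern and of Mathai and Quillen \cite{Chern,MQ}. The parametrization of
the subdifferential is Minty's \cite{Minty}, and integrating forms over such
graphs goes back to Fu \cite{Fu}.

We do not prove \eqref{eq:MS} for all Cartan--Hadamard manifolds, nor in higher
codimension. Without \eqref{eq:wedge}, the Thom form has further terms. The first
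of them appears in dimension four, and its sign is unfavorable.

\subsection{AI disclosure}
The arguments and the text of this article were produced by an AI system.

\section{Preliminaries}

In this section $Z$ is an oriented Cartan--Hadamard manifold of dimension $N$
satisfying \eqref{eq:wedge}, and $\iota:\Sigma^n\to Z$ is a submanifold with
$2\le n<N$ and outward conormal $\nu$. We write $\log_z:=\exp_z^{-1}$. Points of
$TZ$ are pairs $(z,\xi)$, and $E(z,\xi):=\exp_z\xi$. A tangent vector to $TZ$ at
$(z,\xi)$ has a horizontal and a vertical part, both in $T_zZ$.

Fix $\beta>0$ and $u\in C^2(\Sigma)$ with $\partial_\nu u\ge\beta$ on
$\partial\Sigma$. The normal bundle $T^\perp\Sigma$ carries the product of the
volume of $\Sigma$ and Lebesgue measure on the fibres. For
$(p,y)\in T^\perp\Sigma$ put
\[
q(p,y):=|\nabla u(p)|^2+|y|^2,\qquad
S(p,y):=\Hess u(p)-\langle\II(p),y\rangle .
\]
If $e_1,\dots,e_n$ is an orthonormal eigenbasis of $S$ with eigenvalues
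$\lambda_i$, set
\[
\detp S:=\prod_i\max\{\lambda_i,0\},\qquad
\cK:=\sum_{i<j}\Sec(e_i,e_j)\prod_{l\ne i,j}\lambda_l .
\]
Here $\Sec$ is the ambient curvature. The sum $\cK$ is a contraction of $R$ with
the second cofactor tensor of $S$, so it does not depend on the eigenbasis. Note
that $\detp S$ is continuous in $S$, and that $\cK\le0$ when $S\ge0$.

\subsection{The closed form $\Theta$}

Let $\rho\ge0$ be a smooth function on $[0,\infty)$ with compact support in
$[0,\beta^2)$, and define
\begin{equation}\label{eq:psi}
\psi(q):=\frac12\int_q^\infty\rho(\tau)\,d\tau\ \ge0 .
\end{equation}
Take a local oriented orthonormal frame $e_1,\dots,e_N$ of $Z$, with connection
forms $\omega_{ij}=\langle\nabla e_j,e_i\rangle$ and curvature forms
$\Omega_{ij}=\langle R(\cdot,\cdot)e_j,e_i\rangle$. Our sign convention is
$\Omega_{ij}(e_i,e_j)=\Sec(e_i,e_j)$. On $TZ$, the forms
$\theta_i:=d\xi_i+\sum_j\omega_{ij}\xi_j$ give the components of the vertical part
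of a tangent vector. Let $\partial_i$ be the vertical vector with
$\theta_j(\partial_i)=\delta_{ij}$, and put
\[
\sigma_0:=\theta_1\wedge\dots\wedge\theta_N,\qquad
\sigma_1:=\sum_{i<j}\Omega_{ij}\wedge
\big(\partial_j\,\lrcorner\,(\partial_i\,\lrcorner\,\sigma_0)\big).
\]
Neither form depends on the frame. The next lemma is proved in
Appendix~\ref{app:closed}.

\begin{lemma}\label{lem:closed}
The $N$-form $\Theta:=\rho(|\xi|^2)\,\sigma_0+\psi(|\xi|^2)\,\sigma_1$ on $TZ$ is
closed.
\end{lemma}

\subsection{The convex envelope}

Let $U$ be the supremum of all lower semicontinuous convex functions
$\varphi:Z\to(-\infty,+\infty]$ with $\varphi\circ\iota\le u$. Then $U$ is itself
such a function. One competitor equals $\min u$ on a closed geodesic ball
containing $\iota(\Sigma)$ and $+\infty$ elsewhere. Hence $U\ge\min u$, and
$U=+\infty$ outside that ball.

If $U(z)<\infty$, the subdifferential $\partial U(z)$ consists of the
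$\xi\in T_zZ$ such that
\begin{equation}\label{eq:sub}
U(\exp_zw)\ge U(z)+\langle\xi,w\rangle\qquad\text{for all }w\in T_zZ .
\end{equation}
For $x\in Z$, the function $U+\frac12d(x,\cdot)^2$ has a unique minimum point
$P(x)$, and the map $P:Z\to Z$ is $1$-Lipschitz. Both facts hold for any proper
lower semicontinuous convex function on a complete $\mathrm{CAT}(0)$ space
\cite[Section~2.2]{Bacak}. The image of $P$ is bounded. Define
\[
G:Z\to TZ,\qquad G(x):=\big(P(x),\log_{P(x)}x\big).
\]
This map is locally Lipschitz, and $E\circ G=\mathrm{id}$. If $G$ is
differentiable at $x$ and $G(x)=(z,\xi)$, let $a,b:T_xZ\to T_zZ$ be the
horizontal and vertical parts of $dG_x$. The following properties are proved in
Appendices~\ref{app:i}--\ref{app:iii}.

\begin{lemma}\label{lem:envelope}
\begin{enumerate}
\item[(i)] The image of $G$ is $\{(z,\xi):\xi\in\partial U(z)\}$.
\item[(ii)] For almost every $x$, we have $\det(a+b)>0$, and $T:=a(a+b)^{-1}$ is
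symmetric with $0\le T\le I$.
\item[(iii)] If $G$ is differentiable at $x$ and $b$ is invertible, then there is
$p\in\Sigma$ with $\iota(p)=P(x)$ and $u(p)=U(P(x))$.
\end{enumerate}
\end{lemma}

\subsection{A lower bound for the Monge--Amp\`ere mass}

\begin{proposition}\label{prop:mass}
With $u$, $\beta$, $\rho$ and $\psi$ as above,
\begin{equation}\label{eq:mass}
\int_{\R^N}\rho(|\xi|^2)\,d\xi\ \le\
\int_{\{q<\beta^2,\ S\ge0\}}\big(\rho(q)\det S+\psi(q)\,\cK\big)_+
\ \le\ \int_{T^\perp\Sigma}\rho(q)\,\detp S .
\end{equation}
\end{proposition}

\begin{proof}
The second inequality holds because $\cK\le0$ where $S\ge0$. To prove the first,
write $G^*\Theta=D\,d\mathrm{vol}_Z$.

\medskip
\emph{Step 1: The integral of $D$.}
Fix $o\in Z$. For $t\in[0,1]$ put
\[
P_t(x):=\exp_o\big((1-t)\log_oP(x)\big),\qquad
G_t(x):=\big(P_t(x),\log_{P_t(x)}x\big).
\]
This is a locally Lipschitz homotopy from $G$ to $G_1(x)=(o,\log_ox)$. The points
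$P_t(x)$ stay in a fixed ball, so $|\log_{P_t(x)}x|\to\infty$ as $x\to\infty$,
uniformly in $t$. Thus the pullback of $\Theta$ to $[0,1]\times Z$ has compact
support. The restriction of $\Theta$ to the fibre $T_oZ$ is
$\rho(|\xi|^2)\,d\xi$. By Lemma~\ref{lem:closed} and Stokes' theorem for Lipschitz
maps,
\begin{equation}\label{eq:degree}
\int_ZD=\int_ZG_1^*\Theta=\int_{\R^N}\rho(|\xi|^2)\,d\xi .
\end{equation}

\medskip
\emph{Step 2: A formula for $D$.}
Take $x$ as in Lemma~\ref{lem:envelope}(ii), and write $G(x)=(z,\xi)$. Let
$e_1,\dots,e_N$ be an oriented orthonormal eigenbasis of $T$, with eigenvalues
$t_i\in[0,1]$. The vectors $v_i:=(a+b)^{-1}e_i$ satisfy $av_i=t_ie_i$ and
$bv_i=(1-t_i)e_i$. Evaluating $G^*\Theta$ on $v_1,\dots,v_N$ gives
\begin{equation}\label{eq:D}
\frac{D}{\det(a+b)}=\rho(|\xi|^2)\prod_i(1-t_i)
+\psi(|\xi|^2)\sum_{i<j}\Sec(e_i,e_j)\,t_it_j\prod_{l\ne i,j}(1-t_l).
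\end{equation}
The last term is nonpositive. So $D(x)>0$ forces $|\xi|<\beta$ and $t_i<1$ for
all $i$. In particular, $b$ is then invertible.

\medskip
\emph{Step 3: The set $\{D>0\}$ lies over $\Sigma$.}
Define $C^1$ maps on $T^\perp\Sigma$ by
\[
\Psi(p,y):=\big(\iota(p),\nabla u(p)+y\big),\qquad \Phi:=E\circ\Psi ,
\]
and consider the Borel set
\[
\cA:=\{(p,y):\ p\notin\partial\Sigma,\ \ q<\beta^2,\ \ S\ge0,\ \
G(\Phi(p,y))=\Psi(p,y)\}.
\]
We claim that almost every $x$ with $D(x)>0$ belongs to $\Phi(\cA)$.

By Step 2 and Lemma~\ref{lem:envelope}, we have $G(x)=(z,\xi)$ with
$\xi\in\partial U(z)$ and $|\xi|<\beta$, and there is $p$ with $\iota(p)=z$ and
$u(p)=U(z)$. Let $\ell:=\langle\xi,\log_z(\cdot)\rangle$, so that
$\nabla\ell(z)=\xi$ and $\Hess\ell(z)=0$. By \eqref{eq:sub} and
$U\circ\iota\le u$, the function $u-\ell\circ\iota$ attains its minimum over
$\Sigma$ at $p$. If $p$ were a boundary point, the outward derivative of this
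function at $p$ would be at least $\beta-|\xi|>0$, which is impossible at a
minimum. So $p$ is an interior point. The first order condition gives
$\xi=\nabla u(p)+y$ with $y$ normal, and the second order condition gives
$S(p,y)\ge0$. Hence $\Psi(p,y)=G(x)$ and $\Phi(p,y)=x$. This proves the claim.

By the area formula,
\begin{equation}\label{eq:area}
\int_ZD\le\int_{\Phi(\cA)}D_+\le\int_\cA(D_+\circ\Phi)\,|\det d\Phi| .
\end{equation}

\medskip
\emph{Step 4: The integrand on $\cA$.}
On $\{\det d\Phi\ne0\}$, preimages of null sets under $\Phi$ are null. It is
therefore enough to consider density points $(p,y)$ of $\cA$ at which $d\Phi$ is
invertible and Lemma~\ref{lem:envelope}(ii) holds at $\Phi(p,y)$. Since
$G\circ\Phi=\Psi$ on $\cA$, we have $dG\circ d\Phi=d\Psi$ at such a point. Thus
$a':=a\circ d\Phi$ and $b':=b\circ d\Phi$ are the horizontal and vertical parts
of $d\Psi$.

Use the normal connection to identify the tangent space of $T^\perp\Sigma$ with
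$T_p\Sigma\oplus T_p^\perp\Sigma$. For $v$ tangent and $w$ normal, differentiating
$\Psi$ gives
\[
a'v=v,\qquad b'v=Sv+(\text{a normal vector}),\qquad a'w=0,\qquad b'w=w .
\]
It follows that
\[
\det(a+b)\,|\det d\Phi|=|\det(a'+b')|=\det(I+S).
\]
Moreover $T=a'(a'+b')^{-1}$ vanishes on the normal space and equals $(I+S)^{-1}$
on $T_p\Sigma$. Substituting in \eqref{eq:D}, we find
\[
(D\circ\Phi)\,|\det d\Phi|=\rho(q)\det S+\psi(q)\,\cK .
\]
Together with \eqref{eq:degree} and \eqref{eq:area}, this proves
\eqref{eq:mass}.
\end{proof}

\section{Proof of Theorem~\ref{thm:MS}}\label{sec:MS}

Taking a product with a Euclidean space preserves all the hypotheses, so we may
assume $N=n+2$. The function $t\mapsto t^{(n-1)/n}$ is strictly subadditive.
Hence it suffices to treat connected $\Sigma$, and equality cannot hold for
disconnected $\Sigma$.

\medskip
\emph{Step 1: The Neumann problem.}
The left side of \eqref{eq:MS} is positive. Otherwise $\Sigma$ would be closed
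and minimal, and $d(o,\cdot)^2$ would be strictly subharmonic on it. After
multiplying $f$ by a constant, we may assume that the left side equals
$n\int_\Sigma f^{n/(n-1)}$. Then \eqref{eq:MS} is equivalent to
\begin{equation}\label{eq:goal}
\int_\Sigma f^{\frac n{n-1}}\ge|B^n| .
\end{equation}
The normalization is the compatibility condition for Brendle's problem
\[
\dv(f\nabla u)=nf^{\frac n{n-1}}-\sqrt{|\nabla f|^2+f^2|H|^2}
\quad\text{in }\Sigma,\qquad\partial_\nu u=1\quad\text{on }\partial\Sigma .
\]
The right side is Lipschitz, so there is a solution $u\in C^2(\Sigma)$. Where
$q\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:trace}
f\tr S=nf^{\frac n{n-1}}-\sqrt{|\nabla f|^2+f^2|H|^2}
-\langle\nabla f,\nabla u\rangle-f\langle H,y\rangle\le nf^{\frac n{n-1}} .
\end{equation}
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:amgm}
\detp S\le f^{\frac n{n-1}}\qquad\text{on }\{q\le1\},
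\end{equation}
with equality only if $S=f^{1/(n-1)}I$.

\medskip
\emph{Step 2: The inequality.}
Apply Proposition~\ref{prop:mass} with $\beta=1$ and with smooth weights
$\rho_j\ge0$ supported in $(1-1/j,1)$ and satisfying $\int\rho_j(q)\,dq=1$. The
left side of \eqref{eq:mass} tends to $\frac12|\mathbb S^{n+1}|=\pi|B^n|$. Write
$s:=|\nabla u|^2$. For $\tau>s(p)$, let $m(p,\tau)$ be the average of
$\detp S(p,y)$ over the circle $|y|^2=\tau-s(p)$. In polar coordinates on the
two-dimensional fibres, the last term of \eqref{eq:mass} is
\[
\pi\int_{\{s<1\}}\int_{s(p)}^1\rho_j(\tau)\,m(p,\tau)\,d\tau\,dp .
\]
Dominated convergence and \eqref{eq:amgm} now give
\begin{equation}\label{eq:chain}
|B^n|\le\int_{\{s<1\}}m(p,1)\,dp\le\int_{\{s<1\}}f^{\frac n{n-1}}
\le\int_\Sigma f^{\frac n{n-1}} .
\end{equation}
This is \eqref{eq:goal}.

\medskip
\emph{Step 3: The equality case.}
Suppose that equality holds throughout \eqref{eq:chain}. Then for almost every
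$p$ we have $s(p)<1$, and $S(p,y)=f^{1/(n-1)}I$ on the whole circle
$|y|^2=1-s(p)$. Comparing $y$ with $-y$ gives $\II(p)=0$. Equality in
\eqref{eq:trace} then reads $|\nabla f|=-\langle\nabla f,\nabla u\rangle$, which
forces $\nabla f(p)=0$ because $|\nabla u(p)|<1$. By continuity, $\Sigma$ is
totally geodesic, $f$ is constant, and
\[
|\nabla u|\le1,\qquad\Hess u=\lambda g\quad\text{for a constant }\lambda>0 .
\]

Let $p_0$ be a minimum point of $u$. It is interior because $\partial_\nu u=1$.
Normalize $u(p_0)=0$. The function $|\nabla u|^2-2\lambda u$ is constant, hence
zero. On $\partial\Sigma$ we have $|\nabla u|=1$, so $u=1/(2\lambda)$ there. By
the maximum principle, $u<1/(2\lambda)$ in the interior. Along a unit speed
geodesic from $p_0$ we have $u=\lambda t^2/2$, so every such geodesic first meets
$\partial\Sigma$ at time $1/\lambda$, transversally.

Since $\Sigma$ is totally geodesic,
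$\iota\circ\exp_{p_0}=\exp_{\iota(p_0)}\circ\,d\iota$ embeds the closed ball of
radius $1/\lambda$. Thus $\exp_{p_0}$ is a diffeomorphism from this ball onto an
open and closed subset of $\Sigma$, that is, onto $\Sigma$. In polar coordinates
$u=\lambda r^2/2$. Hence $\Hess(r^2/2)=g$, which gives
$g=dr^2+r^2g_{\mathbb S^{n-1}}$. The segments of this Euclidean ball are mapped
to geodesics of $Z$, and these are minimizing. So $\Sigma$ is a flat round ball.
Conversely, constant functions on flat round balls give equality.\qed

\section{Proof of Theorem~\ref{thm:surfaces}}

Part (i) is Theorem~\ref{thm:MS} with $N=3$, $n=2$ and $f=1$. It contains part
(ii) when $\kappa=0$. For $\kappa<0$, rescale so that $\kappa=-1$; then
$A\le3\pi/4$. The function $A\mapsto\sqrt{A^2+4\pi A}$ is concave and vanishes at
zero, so it is subadditive, and we may assume that $\Sigma$ is connected. As in
Section~\ref{sec:MS}, we have $L>0$. We work in $Z=M$, so that the fibres of
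$T^\perp\Sigma$ are lines.

\medskip
\emph{Step 1: A nonlinear Neumann problem.}
Define $\beta_*>0$ by $\sqrt{1+\beta_*^2}=8/5$, and put
$F(s):=2\sqrt{1+\min\{s,\beta_*^2\}}$. We claim that there are
$u\in C^2(\Sigma)$ and $\gamma>0$ with
\begin{equation}\label{eq:nonlinear}
\Delta u=F(|\nabla u|^2)-\gamma|H|,\qquad\partial_\nu u=\gamma,\qquad
\gamma L=\int_\Sigma F(|\nabla u|^2).
\end{equation}
Given $v\in C^1(\Sigma)$, let $\gamma(v):=L^{-1}\int_\Sigma F(|\nabla v|^2)$. The
linear problem
\[
\Delta w=F(|\nabla v|^2)-\gamma(v)|H|,\qquad\partial_\nu w=\gamma(v)
\]
satisfies the compatibility condition, so it has a unique solution of mean zero.
Since $F$ is bounded, $w$ is bounded in $W^{2,3}(\Sigma)$ independently of $v$.
Thus $v\mapsto w$ is a continuous self-map of $C^1(\Sigma)$ with precompact
image. Schauder's theorem gives a fixed point $u$. Its gradient is H\"older
continuous, so $u\in C^2(\Sigma)$ by elliptic regularity.

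Set
\[
\beta:=\min\{\gamma,\beta_*\},\qquad C_0:=\sqrt{1+\beta^2}\le\tfrac85,\qquad
s:=|\nabla u|^2,\qquad C:=\sqrt{1+s}.
\]
On $\{q<\beta^2\}$ we have $F(s)=2C$ and $|y|<\gamma$, and therefore
$\tr S\le2C$. Hence
\begin{equation}\label{eq:bounds}
\det S\le C^2\quad\text{and}\quad\cK=\Sec(T_p\Sigma)\le-1
\qquad\text{on }\{q<\beta^2,\ S\ge0\}.
\end{equation}

\medskip
\emph{Step 2: The weights.}
For $0\le q<\beta^2$ let
\[
\rho(q):=\frac{C_0}{(1+q)\sqrt{\beta^2-q}},\qquad
\psi(q):=\operatorname{arccosh}\frac{C_0}{\sqrt{1+q}},
\]
and extend both functions by zero. They satisfy \eqref{eq:psi}. Writing
$t=\psi(q)$, we have
\begin{equation}\label{eq:positive}
\rho(q)=\frac{\cosh^3t}{C_0^2\sinh t}\ge\sinh t\ge\psi(q),
\end{equation}
because $\cosh^3t/\sinh^2t\ge3\sqrt3/2>(8/5)^2$.

For $c,d>0$,
\[
\int_{-d}^d\frac{dy}{(c^2+y^2)\sqrt{d^2-y^2}}=\frac{\pi}{c\sqrt{c^2+d^2}} .
\]
This identity, together with \eqref{eq:psi} and Fubini's theorem, shows that for
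$s<\beta^2$
\begin{equation}\label{eq:fibres}
\int_\R\rho(s+y^2)\,dy=\frac\pi C,\qquad
\int_\R\psi(s+y^2)\,dy=\pi(C_0-C).
\end{equation}
Integrating the first formula over the disc of radius $\beta$ gives
$\int_{\R^3}\rho(|\xi|^2)\,d\xi=2\pi^2(C_0-1)$.

Approximate $\rho$ from below by an increasing sequence of smooth nonnegative
functions with compact support in $[0,\beta^2)$. Apply
Proposition~\ref{prop:mass} to them and use \eqref{eq:bounds}. The integrands are
dominated by $C^2\rho(q)$, which is integrable by \eqref{eq:fibres}. In the limit,
\[
2\pi^2(C_0-1)\le\int_{\{q<\beta^2\}}\big(C^2\rho(q)-\psi(q)\big)_+ .
\]
By \eqref{eq:positive} the positive part can be dropped. Then \eqref{eq:fibres}
yields
\begin{equation}\label{eq:key}
2\pi(C_0-1)\le\int_{\{s<\beta^2\}}(2C-C_0).
\end{equation}

\medskip
\emph{Step 3: Conclusion.}
The integrand in \eqref{eq:key} is less than $C_0$, so $A>2\pi(1-1/C_0)$. If
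$\gamma\ge\beta_*$, then $C_0=8/5$ and $A>3\pi/4$, contrary to our assumption.
Hence $\beta=\gamma$.

We have $F\ge2>C_0$ everywhere, and $F=2C$ on $\{s<\beta^2\}$. So
\eqref{eq:key} and \eqref{eq:nonlinear} give
\[
2\pi(C_0-1)\le\int_\Sigma\big(F(s)-C_0\big)=\beta L-C_0A .
\]
The Cauchy--Schwarz inequality for the vectors $(1,\beta)$ and
$(2\pi,\sqrt{A^2+4\pi A})$ now shows that
\[
2\pi+\beta\sqrt{A^2+4\pi A}\le C_0(A+2\pi)\le2\pi+\beta L .
\]
Therefore $L^2\ge4\pi A+A^2$.\qed

\appendix

\section{Proof of the technical lemmas}

\subsection{Proof of Lemma~\ref{lem:closed}}\label{app:closed}
Fix $z\in Z$ and choose the frame so that $\omega_{ij}(z)=0$. At points of $T_zZ$,
the structure equations and the second Bianchi identity give
\[
d\theta_i=\sum_j\Omega_{ij}\xi_j,\qquad d\Omega_{ij}=0,\qquad
d|\xi|^2=2\sum_i\xi_i\theta_i .
\]
Consequently
\[
d|\xi|^2\wedge\sigma_0=0,\qquad
d\sigma_0=\sum_{i,j}\xi_j\,\Omega_{ij}\wedge(\partial_i\,\lrcorner\,\sigma_0).
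\]
Every term of $d\sigma_1$ contains a factor $\Omega_{ij}\wedge\Omega_{kl}$, so
$d\sigma_1=0$ by \eqref{eq:wedge}.

Let $\eta_{ij}:=\partial_j\,\lrcorner\,(\partial_i\,\lrcorner\,\sigma_0)$ for
$i<j$. Then $\theta_j\wedge\eta_{ij}=\partial_i\,\lrcorner\,\sigma_0$ and
$\theta_i\wedge\eta_{ij}=-\partial_j\,\lrcorner\,\sigma_0$, while
$\theta_l\wedge\eta_{ij}=0$ for $l\ne i,j$. Since $\Omega_{ji}=-\Omega_{ij}$, we
obtain
\[
d|\xi|^2\wedge\sigma_1
=2\sum_{i<j}\Omega_{ij}\wedge\big(\xi_j\,\partial_i\,\lrcorner\,\sigma_0
-\xi_i\,\partial_j\,\lrcorner\,\sigma_0\big)=2\,d\sigma_0 .
\]
Hence $d\Theta=(\rho+2\psi')\,d\sigma_0$, which vanishes by \eqref{eq:psi}.

\subsection{Proof of item (i) in Lemma~\ref{lem:envelope}}\label{app:i}
Let $G(x)=(z,\xi)$ and $w\in T_zZ$. Compare the values of
$U+\frac12d(x,\cdot)^2$ at $z$ and at $\exp_z(tw)$. By convexity of $U$ and the
first variation formula,
\[
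0\le t\big(U(\exp_zw)-U(z)\big)-t\langle\xi,w\rangle+O(t^2).
\]
Dividing by $t$ and letting $t\downarrow0$ gives \eqref{eq:sub}.

Conversely, let $\xi\in\partial U(z)$ and $x=\exp_z\xi$. In nonpositive curvature
$d(x,\exp_zw)\ge|\xi-w|$, so
\[
U(\exp_zw)+\tfrac12d(x,\exp_zw)^2
\ge U(z)+\langle\xi,w\rangle+\tfrac12|\xi-w|^2\ge U(z)+\tfrac12d(x,z)^2 .
\]
Thus $P(x)=z$ and $G(x)=(z,\xi)$.

\subsection{Proof of item (ii) in Lemma~\ref{lem:envelope}}\label{app:ii}
Suppose that $G$ is differentiable at $x$, with $G(x)=(z,\xi)$. For small
$v\in T_xZ$ write $G(\exp_xv)=(z',\xi')$. Let $\Pi$ be parallel transport from
$z'$ to $z$ along the geodesic joining them, and let $w':=\log_zz'$. Then
\begin{equation}\label{eq:expand}
w'=av+o(|v|),\qquad\Pi\xi'=\xi+bv+o(|v|).
\end{equation}
Applying \eqref{eq:sub} at $z$ and at $z'$ gives
\begin{equation}\label{eq:twosided}
\langle\xi,w'\rangle\le U(z')-U(z)\le\langle\Pi\xi',w'\rangle .
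\end{equation}
From \eqref{eq:expand} and \eqref{eq:twosided} we get
$\langle av,bv\rangle\ge0$.

The inequalities \eqref{eq:twosided} hold for any two points in the image of $G$.
They show that $U\circ P$ is locally Lipschitz, with differential
$v\mapsto\langle\xi,av\rangle$ almost everywhere. In other words,
$d(U\circ P)=G^*\alpha$, where $\alpha$ is the tautological one-form of $TZ$.
Pullback by a Lipschitz map commutes with $d$ in the sense of distributions, so
$G^*d\alpha=0$ almost everywhere. This means that
\[
\langle av,bv'\rangle=\langle av',bv\rangle\qquad\text{for all }v,v' .
\]

Fix a point $x$ with these properties. If $(a+b)v=0$, then
$\langle av,bv\rangle\ge0$ gives $av=bv=0$, and so $v=dE(dG(v))=0$. Hence $a+b$
is invertible. For $w=(a+b)v$ and $\tilde w=(a+b)\tilde v$ we have
\[
\langle Tw,\tilde w\rangle=\langle av,a\tilde v\rangle+\langle av,b\tilde v\rangle,
\qquad
\langle(I-T)w,w\rangle=|bv|^2+\langle av,bv\rangle .
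\]
So $T$ is symmetric and $0\le T\le I$.

It remains to check the orientation. For $\tau\in[0,1]$ and $w\in T_zZ$, let $J$
be the Jacobi field along $t\mapsto\exp_z(t\xi)$ with $J(0)=\tau Tw$ and
$J'(0)=(I-\tau T)w$. Put $Q_\tau w:=J(1)$. The function $|J|^2$ is convex, and its
derivative at $0$ is nonnegative, so it is nondecreasing. Thus $J(1)=0$ implies
$J\equiv0$ and $w=0$, and every $Q_\tau$ is invertible. The map
$Q_0=d(\exp_z)_\xi$ preserves orientation, and therefore so does $Q_1$. Finally,
$dE\circ dG=I$ says that $Q_1=(a+b)^{-1}$.

\subsection{Proof of item (iii) in Lemma~\ref{lem:envelope}}\label{app:iii}
We keep the notation of Appendix~\ref{app:ii}.

\medskip
\emph{Step 1: Quadratic growth of $U$ at $z$.}
In normal coordinates at $z$, the Christoffel symbols vanish at the origin. The
geodesic and parallel transport equations therefore give
\[
\Pi\log_{z'}(\exp_zw)=w-w'+O\big((|w|+|w'|)^3\big).
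\]
Choose $\delta>0$ with $\delta\|ab^{-1}\|\le\frac12$. For small $w\in T_zZ$, take
$v=\delta b^{-1}w$ in \eqref{eq:expand}. Using \eqref{eq:sub} first at $z'$ and
then at $z$, we obtain
\begin{align*}
U(\exp_zw)&\ge U(z')+\langle\Pi\xi',w-w'\rangle+O(|w|^3)\\
&\ge U(z)+\langle\xi,w\rangle+\langle\Pi\xi'-\xi,\,w-w'\rangle+O(|w|^3)\\
&=U(z)+\langle\xi,w\rangle+\delta|w|^2-\delta^2\langle w,ab^{-1}w\rangle+o(|w|^2).
\end{align*}
Hence, for all sufficiently small $w$,
\begin{equation}\label{eq:growth}
U(\exp_zw)\ge U(z)+\langle\xi,w\rangle+\tfrac\delta4|w|^2 .
\end{equation}

\medskip
\emph{Step 2: Raising the envelope.}
Let $\bar u(\zeta):=\min\{u(p):\iota(p)=\zeta\}$, with $\bar u=+\infty$ off
$\iota(\Sigma)$. This function is lower semicontinuous because $\Sigma$ is
compact, and $U\le\bar u$. We must show that $U(z)=\bar u(z)$. Suppose instead
that $U(z)<\bar u(z)$, and define
\[
\varphi(\exp_zw):=U(z)+\langle\xi,w\rangle+\tfrac\delta8|w|^2+\tfrac{\delta}{64}r^2 .
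\]
The Hessian of $\varphi$ at $z$ is $\frac\delta4g$. So for small $r>0$, the
function $\varphi$ is convex on $B_r(z)$ and satisfies $\varphi<\bar u$ there. By
\eqref{eq:growth}, we may also assume that $\varphi<U$ on
$B_r(z)\setminus B_{r/2}(z)$.

Let $\tilde U:=\max\{U,\varphi\}$ on $B_r(z)$ and $\tilde U:=U$ elsewhere. This
function is lower semicontinuous, and it is finite exactly on the convex set
$\{U<\infty\}$. Along each geodesic segment in that set it is locally convex,
hence convex. It also satisfies $\tilde U\le\bar u$. So $\tilde U$ is a competitor
in the definition of $U$. But $\tilde U(z)>U(z)$, a contradiction.

\end{document}
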